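\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\sms}{\smallsetminus}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}\par\nopagebreak\noindent\ignorespaces}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Q}[Thm]{Question}

\begin{document}
\title{Complex linear manifolds in strata of one-forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider algebraic subvarieties of strata of $\Omega M_g$ that are cut
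out by linear equations with complex coefficients in period coordinates.
We prove that their monodromy on absolute periods is irreducible or unitary.
Hence such a variety is $\GL_2^+(\RR)$-invariant as soon as more than $g$ of
its absolute periods are independent, and this bound is sharp in every genus.
It follows that M\"oller's trichotomy holds in all strata and for all
coefficients.
\par
In the generic stratum we classify, up to covers, the varieties not defined
over $\RR$ whose fibers over $M_g$ have dimension at least two. They are strata
of $k$-differentials, continuous families in genus $7$ and $10$, and one
sporadic fourfold in genus $5$. We also show that in the generic stratum a
linear variety with no relative deformations has dimension at most four, with
equality only for covers of one Deligne--Mostow family.
\end{abstract}
\maketitle

\section*{Introduction}

Let $\Omega M_g$ be the space of pairs $(X,\omega)$ of a curve of genus
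$g\geq 2$ and a holomorphic one-form. Each stratum of $\Omega M_g$ has period
coordinates with values in $H^1(X,Z;\CC)$, where $Z$ is the set of zeros of
$\omega$. By a {\em linear manifold} we mean an irreducible closed algebraic
subvariety $B$ of a stratum that is given, near its smooth points, by
homogeneous linear equations in these coordinates. The linear manifolds defined
over $\RR$ are the $\GL_2^+(\RR)$-orbit closures (\cite{EMM15}, \cite{Fi16}).
Among the others are the strata of $k$-differentials for $k\geq 3$ and the ball
quotients of \cite{DM86}. We write $\LL\subset H^1(X,\CC)$ for the local system
spanned by the absolute periods along $B$, and $d$ for its rank.
\par
The main theorem of M\"oller's paper (\cite{Mo08}, Theorem~4.1) concerns linear
manifolds with arbitrary coefficients in the generic stratum
$\Omega M_g(1,\ldots,1)$. It says that such a manifold is the stratum, is the
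hyperelliptic locus, or consists of curves whose Jacobians have extra
endomorphisms. Mirzakhani and Wright (\cite{MW18}) report a gap in its proof.
They establish the statement in every stratum for manifolds defined over $\RR$,
by classifying the orbit closures with $d=2g$. Apisa and Wright (\cite{AW23})
extend the classification to $d\geq g+2$. Both papers depend on the
$\GL_2^+(\RR)$-action, which is lost when the coefficients are complex. Our
first result has no restriction on the stratum or on the coefficients.
\par\medskip\noindent
{\bf Theorem~\ref{main}.} {\em Let $B$ be a linear manifold in any stratum of
$\Omega M_g$. Then $\LL$ is irreducible or consists of classes of holomorphic
one-forms. If $d>g$, then $B$ is defined over $\RR$. For every $g\geq 2$ there
is a linear manifold with $d=g$ that is not defined over $\RR$.}
\par\medskip
For orbit closures, irreducibility is due to Wright (\cite{Wr14}), whose proof
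is dynamical. Combining Theorem~\ref{main} with \cite{MW18} and \cite{AW23}
gives:
\par\medskip\noindent
{\bf Corollary~\ref{tricho}.} {\em A linear manifold $B$ in any stratum, other
than a single $\CC^*$-orbit, is a component of the stratum, is a component of
its hyperelliptic locus, or parameterizes curves whose Jacobians have an
endomorphism ring larger than $\ZZ$. If $d\geq g+2$, then $B$ is a component of
the stratum or the locus of canonical double covers of a component of a stratum
of quadratic differentials.}
\par\medskip
In particular the exceptions that \cite{Mo08} allows for in non-generic strata
are not needed. The proof of Theorem~\ref{main} is prepared in
Section~\ref{secbd}. If $\LL$ splits, a Chern number forces each component of
$\omega$ to vanish somewhere on a compactification. We follow that component
to lower and lower levels of the boundary, until poles of $\omega$ make the
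maximum principle applicable.
\par
In the generic stratum we can replace the third case of the trichotomy by a
list, under one of two conditions that do not involve the genus. We say that $B$
{\em covers} $B_0$ if the general member of $B$ is the pullback of a general
member of $B_0$ under a map of curves, possibly of degree one.
\par\medskip\noindent
{\bf Theorem~\ref{class}.} {\em Let $B$ be a linear manifold in the generic
stratum, not defined over $\RR$, whose fibers over $M_g$ have dimension at
least two. Then $B$ covers one of the following:
\begin{itemize}
\item[(i)] a component of a stratum of $k$-differentials with $k\geq 3$,
\item[(ii)] a sextic manifold in genus $7$ or $10$,
\item[(iii)] the tetrahedral manifold, a fourfold in genus $5$.
\end{itemize}}
\par\medskip\noindent
{\bf Theorem~\ref{ball}.} {\em Let $B$ be a linear manifold in the generic
stratum on which the absolute periods are local coordinates. Then
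$\dim B\leq 4$. If $\dim B=4$, then $B$ covers the Deligne--Mostow family
$(y^3=f(x),\,dx/y)$ with $\deg f=6$.}
\par\medskip
The manifolds in (ii) and (iii) are constructed in Section~\ref{secex}. We have
not found them in the literature. The proof of Theorem~\ref{class} studies the
linear system formed by a fiber of $B\to M_g$, an idea that Benirschke
(\cite{Be24}) uses for totally geodesic subvarieties. We show that the monodromy
of the associated map of curves is a complex reflection group. Real reflection
groups play the same role in the constructions of \cite{EMMW20} and \cite{La26}.
The proof of Theorem~\ref{ball} uses the adjoint forms of Collino and Pirola
(\cite{CP95}).
\par
These two theorems do not classify all non-real linear manifolds in the generic
stratum. The remaining ones have one-dimensional fibers over $M_g$, and either
$d\leq 3$ or a deformation with constant absolute periods. As in \cite{Mo08},
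algebraicity is assumed throughout.

\section{Linear manifolds and their local systems}\label{secloc}

\head{Conventions}
We freely replace $P=B/\CC^*$ by a finite unramified cover of a smooth
Zariski-open subset. We may thus assume that $P$ carries a family of curves with
labelled zeros. The tangent spaces of $B$ form a local system
$\TT\subset H^1(X,Z;\CC)$ on $P$, with an exact sequence
$$0\to R\to\TT\to\LL\to 0 .$$
Here $R\subset\CC^Z/\CC$ is the space of {\em relative deformations}. Its
preimage in $\CC^Z$ is denoted by $\wh R$. The periods of $\omega$ fill an open
subset of $\TT$, so a flat map on $\TT$ that kills $\omega$ at all points is
zero. We put $V=\LL\cap H^{1,0}(X)$, $p=\dim V$ and $q=d-p$.
\par
We write $\langle\cdot,\cdot\rangle$ for the intersection pairing and
$h(a)=\frac i2\langle a,\ol a\rangle$ for the flat Hermitian form, which is
positive on $H^{1,0}$ and negative on $H^{0,1}$. The Kodaira--Spencer class of
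$c\in\wh R$ is represented, up to sign, by the vector fields $c_z/\omega$ on
punctured discs around the points $z\in Z$. Hence for families of holomorphic
forms $\eta$ and $\beta$ we have, up to a non-zero constant,
\begin{equation}\label{ks}
\langle\nabla_c\eta,\beta\rangle=\sum_{z\in Z}c_z\,\Res_z\frac{\eta\beta}{\omega}.
\end{equation}

\head{Hodge theory}
We abbreviate `variation of Hodge structures' by VHS.

\begin{Lemma}\label{subvhs}
Consider an algebraic family of curves and a local subsystem of $H^1(X,\CC)$
that is generated by classes of holomorphic one-forms on some of the fibers.
Then each of its local subsystems is a complex sub-VHS, and each constant one
lies in $H^{1,0}$.
\end{Lemma}

\begin{proof}
By \cite{De87}, Proposition~1.13, the VHS is a sum $\bigoplus\VV_i\otimes W_i$
with pairwise non-isomorphic irreducible local systems $\VV_i$ carrying a VHS
and constant Hodge structures $W_i$. A local subsystem has the form
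$\bigoplus\VV_i\otimes W_i'$. If $\VV_i$ has two Hodge types, then $W_i$ has
only one, and every $W_i'$ gives a sub-VHS. If $\VV_i$ has one type, then the
$(1,0)$-part of $\VV_i\otimes W_i$ is flat. By hypothesis it then contains
$\VV_i\otimes W_i'$.
\end{proof}

The lemma applies to $\LL$. We call a sub-VHS {\em definite} if it lies in
$H^{1,0}$, or equivalently if $h\geq 0$ on it.

\begin{Lemma}\label{mixed}
{\rm (i)} The relative class of every $\eta\in V$ lies in $\TT$.
\par
{\rm (ii)} If $\LL$ has no non-zero constant subsystem, then the relative class
of every holomorphic form in $\ol\LL$ lies in $\ol\TT$.
\par
{\rm (iii)} If $\LL=\ol\LL$, then $B$ is defined over $\RR$.
\end{Lemma}

\begin{proof}
Let $\wh\LL\subset H^1(X,Z;\CC)$ be the preimage of $\LL$. It is an extension of
$\LL$ by the constant system $\CC^Z/\CC$ of type $(0,0)$, and $F^1\wh\LL$
consists of the relative classes of the forms in $V$. Let $C$ be the largest
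constant quotient of $\wh\LL$, and let $C_0\subset C$ be the image of
$\CC^Z/\CC$. We apply the theorem of the fixed part (\cite{SZ85}, \S4) to the
dual of the real variation of mixed Hodge structures
$\wh\LL\oplus\ol{\wh\LL}$. It shows that the image $F^1C$ of $F^1\wh\LL$ is
independent of the point, and that $F^1C\cap C_0=0$.
\par
Choose a linear map $C/C_0\to C$ that inverts the projection on $F^1C$. Since
$\wh\LL/\TT$ is constant, we obtain a flat map
$$\LL\to C/C_0\to C\to\wh\LL/\TT$$
that sends $\eta\in V$ to its relative class modulo $\TT$. It kills $\omega$
everywhere, so it is zero. This proves (i).
\par
Under the hypothesis of (ii), semisimplicity gives $C=C_0$, hence $F^1C=0$. The
kernel of $\wh\LL\to C$ is contained in $\TT$ and contains $\omega$ everywhere,
so it equals $\TT$. Thus $\ol\TT$ is the corresponding kernel for $\ol\LL$, and
it contains $F^1$ for the same reason. If $\LL=\ol\LL$, the constant part of
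$\LL$ is real and lies in $H^{1,0}$, so it is zero. The description of $\TT$ as a
kernel now shows that $\TT=\ol\TT$.
\end{proof}

\begin{Lemma}\label{move}
{\rm (i)} If $\omega$ moves in $B$ with $X$ fixed and its zeros $z$ have
velocities $\dot z$, then $(\eta(\dot z))_{z\in Z}\in\wh R$ for all $\eta\in V$.
\par
{\rm (ii)} If $R=0$, the fibers of $B\to M_g$ are one-dimensional.
\par
{\rm (iii)} In the generic stratum, the components of the fibers of $B\to M_g$
are open subsets of the spaces $V$.
\end{Lemma}

\begin{proof}
The relative class of the fixed form $\eta$ stays in $\TT$ by
Lemma~\ref{mixed}, and its derivative is $(\eta(\dot z))_z$. This is (i). If
$R=0$, the numbers $\eta(\dot z)$ are all equal. Their sum, counted with the
multiplicities of the zeros, vanishes by Abel's theorem. So they all vanish
along the fiber, and the zeros do not move. This gives (ii). In the generic
stratum the path $\omega+\tau\eta$ stays in the stratum for every holomorphic
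$\eta$, and its derivative in period coordinates is the relative class of
$\eta$. By Lemma~\ref{mixed} the tangent space to the fiber is $V$, and $V$ is
constant along the fiber.
\end{proof}

\section{Admissible maps and the boundary}\label{secbd}

This section contains the technical core of Theorem~\ref{main}. The argument is
an induction through the boundary, so here we also admit linear manifolds in
generalized strata (\cite{CMS}, Section~3.1). The curve $X$ may then be
disconnected and $\omega$ may have a set of poles $\Pi$. With $Z$ the set of the
other marked points, we have $\TT\subset H^1(X\sms\Pi,Z;\CC)$. We call $B$
{\em polar} if $\omega$ has a pole of order at least two on every component
of $X$. We assume that $B$ is polar or lies in a stratum of $\Omega M_g$.
\par
A map of local systems $\pi:\TT\to H^1(X,\CC)$ is called {\em admissible} if
$\pi(\omega)\in H^{1,0}(X)$ at every point of $B$. Its image is a sub-VHS by
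Lemma~\ref{subvhs}.

\subsection{The compactification}
After a finite cover, $P$ is dense in a complete normal variety $\ol P$ with a
finite map to the projectivized moduli space of multi-scale differentials
(\cite{BCGGM}). Let $\xi$ be the tautological line bundle on $\ol P$. A local
generator $\omega$ of $\xi$ has a non-zero limit exactly on the components of
top level.
\par
Fix $x\in\ol P$. On a smooth curve near $x$, the {\em lower part} is the
subsurface that degenerates to the levels of $x$ below the top. Let
$\TT^\top\subset\TT$ consist of the classes that vanish on all relative cycles
in the lower part, and put $\TT^\bot=\TT/\TT^\top$. If $x$ has only one level,
then $\TT^\top=\TT$. Otherwise let $D$ be a component through $x$ of the divisor
on which the parameter of the first level passage vanishes. We use the following
result of \cite{Be23} and \cite{BDG22}, Theorem~1.5. See \cite{CMS}, Section~3,
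for generalized strata.
\par\medskip\noindent
(L) {\em A general point of $D$ has exactly two levels $(X^\top,\omega^\top)$
and $(X^\bot,\omega^\bot)$ and no horizontal nodes. The periods
$[\omega^\top]\in\PP\TT^\top$ and $[\omega^\bot]\in\PP\TT^\bot$ together are
local coordinates on $D$ at such a point.}
\par\medskip
Each component of $X^\bot$ contains the lower end of a node or is a connected
component of the whole curve. In both cases it carries a pole of order at least
two.
\par
Choose a small neighborhood $U$ of $x$ with $U\cap P$ connected. Restricting the
arguments of the boundary parameters to intervals, we cover $U\cap P$ by
finitely many connected {\em sectors}. On each sector the curves are marked, and
$\TT$, $\TT^\top$ and $\pi$ are constant. The periods of a generator $\omega$ of
$\xi$ grow at most logarithmically on a sector, and hence so does the Hodge norm
of $\pi(\omega)$. Therefore an admissible map extends to a regular map
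$$\sigma:\xi\to f_*\omega_{X/\ol P},\qquad\omega\mapsto\pi(\omega),$$
into the Hodge bundle of the family $f$ of stable pointed curves over $\ol P$.

\subsection{Deforming the top level}
The next lemma is a variant of the deformations near the boundary used in
\cite{MW17}.

\begin{Lemma}\label{surgery}
For each sector there is a ball around $0$ in $\TT^\top$ with the following
properties. For $b$ in the sector and $v$ in the ball, the class $\omega_b+v$ is
realized in the stratum on a curve $X_{b,v}$ that is $2$-quasiconformal to
$X_b$, and $\pi(\omega_b+v)\in H^{1,0}(X_{b,v})$. If $b$ tends to a general point
of $D$ and $v$ tends to $v_0$ in the ball, then $X_{b,v}$ tends to a stable
pointed curve. Its lower level is $X^\bot$, and its top level is the deformation
of $X^\top$ with periods $\omega^\top+v_0$.
\end{Lemma}

\begin{proof}
Represent $v$ by a smooth closed form $\wt v$ that depends linearly on $v$ and
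continuously on $b$ up to the boundary. We can take $\wt v$ to be zero on the
lower part, on the plumbing annuli adjacent to it, and near $Z$. We can also take
it to be a constant multiple of $du/u$ near each pole of top level, and of
$d\arg u$ on the plumbing annulus of each horizontal node of top level, where
$u$ is a local coordinate. The limit of $\omega_b$ at $x$ has no zeros on the
support of $\wt v$ and has non-zero residues at the horizontal nodes. Hence
$|\wt v|\leq\frac14|\omega_b|$ pointwise, for all $b$ and all $v$ in a fixed
ball.
\par
The closed form $\omega_b+\wt v$ is then meromorphic for a unique complex
structure $X_{b,v}$ and has the same orders of zeros and poles as $\omega_b$.
The bound on the dilatation and the description of the limit follow from the
construction. The class $\pi(\omega_b+v)$ is of type $(1,0)$ for $v$ near $0$,
since the deformed point lies in $B$. This is a holomorphic condition on $v$, so
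it holds on the whole ball.
\end{proof}

\subsection{A criterion for definiteness}
We now prove the main result of this section.

\begin{Prop}\label{definite}
The image of an admissible map $\pi$ is definite in each of the following cases.
\begin{itemize}
\item[(a)] The map $\sigma$ has a zero on $\ol P$.
\item[(b)] $B$ is polar.
\end{itemize}
\end{Prop}

\begin{proof}
Both statements are clear for $\dim B=1$. We deduce (a) from (b) in smaller
dimensions, and then (b) from (a) in the same dimension.
\par\smallskip
{\it Proof of (a).} Let $x$ be a zero of $\sigma$. We first show that $h$ is
positive definite on $E=\pi(\TT^\top)$. Choose a holomorphic arc $b(\tau)$ with
$b(0)=x$ and $b(\tau)\in P$ for $\tau\neq0$, and let $\tau\to0$ through positive
values. Since $\sigma(x)=0$, the periods of $\pi(\omega_b)$ are
$O(\tau\log\tau)$. Let $v\in\TT^\top$ be small with $\pi(v)\neq0$. The squared
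Hodge norm of the flat class $\pi(v)$ on $X_b$ is at least a positive constant
times $|\log\tau|^{-1}$, by \cite{Sc73}. The Hodge norms of $X_b$ and $X_{b,v}$
are uniformly comparable, and $h$ is the squared Hodge norm on holomorphic
classes. Lemma~\ref{surgery} therefore gives a constant $\varepsilon>0$ with
$$\varepsilon\,|\log\tau|^{-1}\leq h(\pi(\omega_b+v))=h(\pi(v))+O(\tau\log\tau).$$
Hence $h(\pi(v))>0$. This proves (a) if $x$ has only one level.
\par
Otherwise let $D$ be as above, and let $N$ be the logarithm of the monodromy
around $D$. This monodromy is a product of powers of the Dehn twists about the
vanishing cycles, all of the same sign, so $N(\TT)\subset\TT^\top$. The space
$N(\pi(\TT))=\pi(N(\TT))$ is isotropic for $h$ and lies in $E$, so it is zero.
Thus every $a\in\pi(\TT)$ vanishes on the vanishing cycles. It has restrictions
$a^\top\in H^1(X^\top)$ and $a^\bot\in H^1(X^\bot)$, and
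\begin{equation}\label{hsum}
h(a)=h(a^\top)+h(a^\bot).
\end{equation}
Write $\pi=\pi_1+\pi_2$, where $\pi_1$ has values in $E$ and $\pi_2$ has values
in its $h$-orthogonal complement. The map $\pi_2$ factors through $\TT^\bot$. It
remains to show that $h\geq0$ on its image.
\par
Let $b$ tend, within a sector, to a general point $x'$ of $D$. Then $\omega_b$
tends to $\omega^\top\in\TT^\top$, and $\pi_1(\omega_b)$ tends to
$\pi(\omega^\top)\in E$. The number $h(\pi(\omega^\top))$ is the squared Hodge
norm of $\sigma(x')$. It is $O(|\tau|^2\log|\tau|)$ when $x'$ tends to $x$ along
an arc in $D$ with parameter $\tau$. So we can choose $x'$ to make it as small as
we wish. On each of the finitely many sectors fix a linear right inverse
$\iota:E\to\TT^\top$ of $\pi$. Since $h$ is positive definite on $E$, there is an
open set of points $x'\in D$, all approached by one sector, for which
Lemma~\ref{surgery} applies to $v=-\iota(\pi_1(\omega_b))$.
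\par
For this $v$ we have $\pi(\omega_b+v)=\pi_2(\omega_b)$, so this class is
holomorphic on $X_{b,v}$. After division by the scale of the lower level it
converges to $\pi_2(\omega^\bot)$. The corresponding holomorphic forms have
bounded norm, so a subsequence converges on each component of the limit curve.
Hence $\pi_2(\omega^\bot)^\bot$ is holomorphic on $X^\bot$, and
$\pi_2(\omega^\bot)^\top$ is holomorphic on a curve that depends only on
$(X^\top,[\omega^\top])$.
\par
Now move $x'$ in $D$ and keep its top level fixed. By (L) the classes
$[\omega^\bot]$ fill an open subset of $\PP\TT^\bot$. Consequently $a^\top$ is
holomorphic on one fixed curve for all $a\in\pi_2(\TT^\bot)$, and so
$h(a^\top)\geq0$. Moreover, the lower levels of the points of $D$ with this top
level form a polar linear manifold with tangent space $\TT^\bot$, of smaller
dimension than $B$. The map $w\mapsto\pi_2(w)^\bot$ is flat and is defined along
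a Zariski-open subset of $D$, because $\TT^\top$, $\pi$ and $h$ are. We have shown
that it is admissible on an open set, so it is admissible everywhere. By
induction $h(a^\bot)\geq0$, and \eqref{hsum} completes the proof of (a).
\par\smallskip
{\it Proof of (b).} Let $\wt P\to\ol P$ be a projective resolution. Shrinking
$P$, we regard it as an open subset of $\wt P$. We claim that $\xi^{-1}$ is big.
On the $j$-th component of $X$ choose a pole of order $k_j+1\geq2$, and let
$\psi_j$ be the cotangent line bundle at that pole. The leading coefficient of
$\omega$ is a non-zero regular map $\xi\to\psi_j^{-k_j}$ (compare \cite{Ch19}).
So, in additive notation, $-\xi-k_j\psi_j$ is effective. The class
$\Psi=\sum k_j\psi_j$ is pulled back from the image of $\wt P$ in
$\prod\ol M_{g_j,n_j}$. It is big on that image, since $\psi$-classes are nef, and
are big on every subvariety not contained in the boundary (\cite{Ke99}, \S4). A
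general fiber over the image maps generically finitely to the projective space
of rescalings of the components, so $-\xi$ is big on it. Thus $-\xi+m\Psi$ is big
for large $m$. Adding an effective class to it gives a multiple of $-\xi$, which
proves the claim.
\par
Hence some power $\xi^{-m}$ has a non-zero section $F$ that vanishes on
$\wt P\sms P$. We view $F$ as a homogeneous function on $B$. By (a) we may assume
that $\sigma$ has no zero. Then $h(\pi(\omega))$ is bounded away from zero for a
local generator $\omega$ of $\xi$. So the function
$|F(\omega)|^2/h(\pi(\omega))^m$ on $P$ tends to zero at infinity, and it attains
a positive maximum at some $\omega$. If $\pi(\TT)$ is not definite, there is a
$v\in\TT$ at this point with $0\neq\pi(v)\in H^{0,1}$. Then
$$h(\pi(\omega+\tau v))=h(\pi(\omega))+|\tau|^2h(\pi(v))<h(\pi(\omega)),$$
so $|F(\omega+\tau v)|<|F(\omega)|$ for all small complex $\tau\neq0$. This
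contradicts the maximum principle.
\end{proof}

\section{Linear manifolds not defined over $\RR$: Examples}\label{secex}

\head{Strata of $k$-differentials}
A primitive $k$-differential with poles of order less than $k$ has a canonical
cyclic cover $X$, on which it is the $k$-th power of a holomorphic form $\omega$.
The deck group acts on $\omega$ by a faithful character $\chi$. A component of a
stratum of such differentials gives a linear manifold with $\TT=H^1(X,Z)_\chi$
(\cite{BCGGM19}). For $k\geq3$ it is not defined over $\RR$. We need two
instances.
\par
The first consists of the forms $dx/y$ on the curves
\begin{equation}\label{sharp}
y^2=x\,f(x^2),\qquad f\ \text{monic of degree } g .
\end{equation}
The automorphism $(x,y)\mapsto(-x,iy)$ has two eigenspaces in $H^1(X,\CC)$, both
of dimension $g$. So this manifold has $d=g$.
\par
The second is the Deligne--Mostow family of the forms $dx/y$ on $y^3=f(x)$ with
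$f$ squarefree of degree six. It lies in the generic stratum of genus $4$ and has
$R=0$ and $(p,q)=(1,3)$.

\head{The sextic manifolds}
Consider the curves $y^6=f(x)$ with $f$ squarefree of degree $4$ or $6$. They
have genus $7$ and $10$. The forms $A(x)\,dx/y^5$, with $\deg A\leq2$ and
$\deg A\leq3$ respectively, make up a full eigenspace $H^1(X)_\chi$, and the
general one has simple zeros. The monodromy of this eigenspace preserves a
positive definite Hermitian lattice over $\ZZ[\zeta_3]$, so it is finite. Hence
every subspace $\LL\subset H^1(X)_\chi$ is a local system on a finite cover. The
condition $[\omega]\in\LL$ is then both algebraic and linear on the stratum of
$6$-differentials. We call the result a {\em sextic manifold} if $\LL$ is a
proper subspace of dimension at least two whose general member has simple zeros.
These manifolds come in continuous families. They show that a definite $\LL$ can
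be reducible.

\head{The tetrahedral manifold}
Put $F_a(s)=s^3(s+2)-a(2s+1)$. For distinct $a,b\in\CC\sms\{0,1\}$ consider the
curve of genus $5$ and the forms
\begin{equation}\label{tet}
X:\ y_1^2=F_a(s),\quad y_2^2=F_b(s),\qquad
\omega=\alpha\,\frac{ds}{y_1}+\beta\,\frac{ds}{y_2}.
\end{equation}

\begin{Prop}\label{tetra}
The pairs \eqref{tet} with simple zeros are dense in a four-dimensional linear
manifold in the generic stratum of genus $5$. It is not defined over $\RR$.
\end{Prop}

\begin{proof}
Let $x=y_1/y_2$, a function of degree $8$. The zeros of $ds/y_1$ are the poles of
$x$. So the zeros of $\omega=(\alpha+\beta x)\,ds/y_1$ form a fiber
$x^{-1}(x_0)$. The function $\lambda=s^3(s+2)/(2s+1)$ is branched over
$0,1,\infty$, each time with ramification $(3,1)$, and
$x^2=(\lambda-a)/(\lambda-b)$. Hence $x$ has six branch points, each with
ramification $(3,3,1,1)$, given by $x^2\in\{a/b,\,(a-1)/(b-1),\,1\}$. As $X$ has
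finitely many involutions, it determines $x$ up to a scalar and finitely many
choices. So it determines $(a,b)$ up to finitely many choices, and the family has
dimension four.
\par
With $m=s(s+1)$ and $n=2s+1$ we have $d\lambda/ds=6m^2/n^2$, and therefore
$$\frac{ds}{y_1}=\frac{w\,d\lambda}{6\sqrt{\lambda-a}},\qquad w=\frac{n^{3/2}}{m^2}.$$
Denoting derivatives with respect to $\lambda$ by primes, one finds
\begin{gather*}
\lambda(1-\lambda)=\frac{m^3(2-m)}{n^2},\qquad 1-2\lambda=\frac{1+2m-2m^2}{n},\\
\frac{w'}{w}=-\frac{(5m+2)n}{6m^3},\qquad
\frac{w''}{w}=\frac{(55m^2+50m+10)n^2}{36m^6}.
\end{gather*}
It follows that
$\lambda(1-\lambda)w''+\frac53(1-2\lambda)w'-\frac54w=0$. So the eight local
branches of $\omega$ on the $x$-line span a space of dimension two. In other
words, $\omega$ takes values in a summand $\rho\subset x_*\CC$ of generic rank
two, which is locally independent of the parameters. It has no constant part,
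since the trace of $\omega$ vanishes. Its stalk at each branch point is non-zero,
since there are unramified sheets. The class of $\omega$ in $H^1(X,Z)$ thus lies
in the flat summand $H^1_c(\PP^1\sms\{x_0\},\rho)$, whose dimension is at most
$6-2=4$ by the Euler characteristic formula. Hence the family is linear.
\par
The quadratic invariant of the quartic $F_a$ vanishes for all $a$. Both elliptic
curves in \eqref{tet} therefore have $j=0$. So $\LL$ is spanned by $ds/y_1$ and
$ds/y_2$, and it is not real.
\end{proof}

The deck group of $x$ acts freely on the two unramified points over a branch
point. So it has order two, and there is no symmetry of order $k\geq3$ that
accounts for the complex coefficients.

\section{Irreducibility and endomorphisms of the Jacobian}\label{secmain}

\begin{Thm}\label{main}
Let $B$ be a linear manifold in any stratum of $\Omega M_g$. Then $\LL$ is
definite, or it is irreducible on every finite cover. If $d>g$, then $B$ is
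defined over $\RR$. For every $g\geq2$ there is a linear manifold with $d=g$ that
is not defined over $\RR$.
\end{Thm}

\begin{proof}
Suppose that, on some finite cover, $\LL_1\subset\LL$ is a local subsystem of
rank $d_1$ with $0<d_1<d$. By semisimplicity it suffices to prove that every such
$\LL_1$ is definite. By Lemma~\ref{subvhs} the $h$-orthogonal projection
$\pi:\TT\to\LL\to\LL_1$ is admissible. By Proposition~\ref{definite}(a) we only
have to show that $\sigma$ has a zero.
\par
Suppose it has none. Let $\wt P\to\ol P$ be a projective resolution with normal
crossing boundary. Then $\sigma$ makes $\xi$ a subbundle of the Deligne extension
of $\LL_1$. The local monodromies are unipotent, so this extension has vanishing
rational Chern classes (\cite{EV86}, Appendix~B). The quotient by $\xi$ has rank
$d_1-1$, which gives $c_1(\xi)^{d_1}=0$. In particular $c_1(\xi)^{d-1}=0$.
\par
Let $W\subset\wt P$ be a general complete intersection of dimension $d-1$. The
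bundle $\xi$ is also the line subbundle of the Hodge bundle spanned by $\omega$.
For such a subbundle, the integral over $W\cap P$ of the top power of the Chern
form of the Hodge metric converges and equals $c_1(\xi)^{d-1}\cdot W$
(\cite{Ko87}, Theorem~5.20; see also \cite{Ng25}). This metric is $h(\omega)$.
Its Chern form is thus the pullback, under the absolute period map, of the
non-degenerate invariant $(1,1)$-form on the space of positive lines in $\PP\LL$.
The period map is generically a local isomorphism on $W$. So the integrand has
constant sign and is not identically zero, a contradiction.
\par
If $d>g$, then $\LL$ is not definite and $\LL\cap\ol\LL\neq0$. Irreducibility
gives $\LL=\ol\LL$, and Lemma~\ref{mixed}(iii) applies. The last statement is
example \eqref{sharp}.
\end{proof}

\begin{Cor}\label{tricho}
Let $B$ be a linear manifold of dimension at least two in any stratum of
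$\Omega M_g$. Then one of the following holds.
\begin{itemize}
\item[(i)] $B$ is a component of the stratum.
\item[(ii)] $B$ is a component of the hyperelliptic locus of the stratum.
\item[(iii)] The Jacobians of the curves in $B$ have an endomorphism ring larger
than $\ZZ$.
\end{itemize}
If $d\geq g+2$, then $B$ is a component of the stratum or the locus of canonical
double covers of a component of a stratum of quadratic differentials.
\end{Cor}

\begin{proof}
If $d>g$, then $B$ is defined over $\RR$, so it is an orbit closure of rank
$d/2$. By \cite{MW18}, Theorem~1.1, an orbit closure of rank $g$ is as in (i) or
(ii). By \cite{AW23}, Theorem~1.1, one of rank at least $g/2+1$ is as in the last
statement.
\par
It remains to prove (iii) for $d<2g$, which is essentially \cite{Mo08},
Lemma~4.2. In this case $H^1(X,\CC)=\bigoplus\VV_i\otimes W_i$ is reducible. Let
$\mathcal E$ be the algebra of flat endomorphisms of $H^1(X,\QQ)$. If there are
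several summands, the center of $\mathcal E$ is larger than $\QQ$ and of type
$(0,0)$. Suppose there is only one summand. The curves are not all isomorphic,
for otherwise $R=0$ and $\dim B=1$ by Lemma~\ref{move}(ii). By Torelli's theorem
$\VV_1$ has two Hodge types. So $W_1$ has only one, and $\mathcal E\neq\QQ$ is of
type $(0,0)$.
\end{proof}

\section{The generic stratum: Linear systems and reflection groups}\label{secclass}

\begin{Thm}\label{class}
Let $B$ be a linear manifold in the generic stratum, not defined over $\RR$,
whose fibers over $M_g$ have dimension at least two. Then $B$ covers a component
of a stratum of $k$-differentials with $k\geq3$, a sextic manifold, or the
tetrahedral manifold.
\end{Thm}

Throughout this section $B$ is as in the theorem. By Lemmas~\ref{mixed} and
\ref{move} we have $\LL\neq\ol\LL$ and $p\geq2$. We may regard $B$ as the set of
forms with simple zeros in a vector bundle with fibers $V$ over a smooth variety
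$M$, where $M\to M_g$ is an immersion. The zeros are no longer labelled. The
monodromy may permute them, and it preserves $\wh R$.

\subsection{The local system attached to $V$}
Let $Y$ be the normalization of the image of $X$ in $\PP V^\vee$, and let
$\phi:X\to Y$ be the induced map. After shrinking $M$, the map $\phi$ and the
base points of $V$ are topologically constant. Let $Y^\circ$ be the complement of
the branch points and of the images of the base points. The zeros of a general
$\omega\in V$ are the base points and the fibers over the points
$y_1,\ldots,y_n\in Y^\circ$ of a hyperplane section.
\par
For a local coordinate $u$ at $y\in Y^\circ$, a form $\eta\in V$ gives a vector
$((\eta/du)(x))_{x\in\phi^{-1}(y)}$. Let $\rho_y$ be the span of these vectors
for all $\eta$, all nearby points of $Y^\circ$ and all nearby curves in $M$. By
analytic continuation this defines a local subsystem $\rho\subset\phi_*\CC$ on
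the family of the curves $Y^\circ$. Let $r$ be its rank, and let $G$ be its finite
monodromy group on one curve $Y^\circ$. Evaluation on a sheet $x$ is a non-zero
functional $\ell_x$ on $\rho_y$. These functionals form one $G$-orbit, and they
span $\rho_y^\vee$. We write $H^1(\rho)\subset H^1(X,\CC)$ for the summand given
by $\rho$. It contains $\LL$.
\par
Identifying sheets with the same functional gives a factorization
$X\to X_0\to Y$ such that $V$ is pulled back from $X_0$. The form $\omega_0$ on
$X_0$ that corresponds to $\omega$ has simple zeros, and their preimages lie in
$Z$. So the periods of $\omega_0$ are linear functions of those of $\omega$. The
pairs $(X_0,\omega_0)$ are therefore dense in a linear manifold in a generic
stratum, with the same $\LL$ and $V$. Replacing $B$ by it, we assume from now on
that {\em the functionals $\ell_x$ are pairwise distinct}. In particular the local
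monodromy $\gamma_b\in G$ at a branch point $b$ is non-trivial.

\begin{Lemma}\label{rho}
We have $\LL^{0,1}=H^{0,1}(\rho)$ and $\rho\cap\ol\rho=0$. The space $\wh R$
contains $\rho_{y_1}\oplus\cdots\oplus\rho_{y_n}$, extended by zero at the base
points.
\end{Lemma}

\begin{proof}
If $p=2$, then $n=1$, and Lemma~\ref{move}(i) gives $\rho_{y_1}\subset\wh R$. If
$p\geq3$, take $\omega$ near a general tangent hyperplane, so that $y_1$ and $y_2$
lie in a small disc in $Y^\circ$. A loop around the dual hypersurface exchanges
the fibers over $y_1$ and $y_2$ sheet by sheet and fixes the other zeros. Apply
Lemma~\ref{move}(i) to a motion with $\dot y_1\neq0$ and $\dot y_2=0$, and
subtract from the resulting vector its image under this loop. We obtain
\begin{equation}\label{diff}
(c,-c,0,\ldots,0)\in\wh R\qquad\text{for all } c\in\rho_{y_1}.
\end{equation}
\par
Let $\beta$ be a holomorphic form with $\langle\LL,\beta\rangle=0$. Then the left
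side of \eqref{ks} vanishes for all $\eta\in V$. Choose $\eta$ such that the
function $\eta/\omega$ on $Y$ has a pole at $y_1$ and, if $p\geq3$, none at $y_2$.
Using the vectors just found we get $\sum_x c_x\,(\beta/du)(x)=0$ for all
$c\in\rho_{y_1}$. This holds for an open set of points $y_1$, so
$\langle H^1(\rho),\beta\rangle=0$. Hence $H^{0,1}(\rho)\subset\LL^{0,1}$, which
is the first claim.
\par
Suppose that $\rho_0=\rho\cap\ol\rho$ is non-zero. By the definition of $\rho$
some form in $V$ has a non-zero component in $\rho_0$. So $H^1(\rho_0)$ is
non-zero and real, and $0\neq H^{0,1}(\rho_0)\subset\LL$. By Theorem~\ref{main},
$\LL$ is irreducible, hence contained in $H^1(\rho_0)$. Then
$V\subset H^{1,0}(\rho_0)\subset\ol\LL$, which forces $\LL=\ol\LL$. This
contradiction proves the second claim. In particular $\rho$ does not contain the
constants, so it has no non-zero invariants.
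\par
Finally let $p\geq3$. The triples $(y_1,y_2,\omega)$ form a Zariski-open subset of
a vector bundle over a Zariski-open subset of $Y^\circ\times Y^\circ$. So we can
transport \eqref{diff} to $(\gamma c,-c,0,\ldots,0)$ for every $\gamma\in G$. The
differences $(\gamma-1)c$ span $\rho_{y_1}$, and the points $y_j$ are permuted
transitively.
\end{proof}

\subsection{Collisions of zeros}
Let $\Delta\subset V$ be an irreducible hypersurface, varying with $X\in M$, along
which some zeros collide. Let $\omega_0$ be a general point of $\Delta$. For a
nearby point of $B$, each short path between two colliding zeros defines a
functional on $\TT$. We call these the {\em vanishing functionals}.

\begin{Lemma}\label{collide}
The vanishing functionals span a line. If $\eta\in V$ vanishes to order at least
$m-1$ at every zero of order $m$ of $\omega_0$, then $\eta$ is tangent to
$\Delta$.
\end{Lemma}

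\begin{proof}
Let $\TT_0\subset\TT$ be the common kernel of the vanishing functionals. It is a
proper subspace, because a short saddle connection has a non-zero period. We view
$\TT_0$ as a subspace of the period coordinates of the stratum of $\omega_0$. The
union of the hypersurfaces $\Delta$ over $M$ has dimension $\dim B-1$. Near
$\omega_0$ it is immersed in that stratum, and its periods lie in $\TT_0$ by
continuity. Hence $\TT_0$ is a hyperplane and is the tangent space of this union.
\par
By Lemma~\ref{mixed}(i) and continuity, the class of any $\eta\in V$ relative to
the zeros of $\omega_0$ lies in $\TT_0$. Under the vanishing hypothesis the
first-order deformation $\omega_0+\varepsilon\eta$ is tangent to the stratum, and
its derivative in period coordinates is that class. So it is tangent to the
union. As it fixes $X$, it is tangent to $\Delta$.
\end{proof}

\begin{Prop}\label{refl}
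{\rm (i)} If $p\geq3$, then $r=1$.
\par
{\rm (ii)} For every branch point $b$ the element $\gamma_b$ is a complex
reflection.
\par
{\rm (iii)} Every base point $z$ lies over a branch point $b$. For a sheet $x$
adjacent to $z$, the functional $\ell_x$ is an eigenvector of $\gamma_b$ with
eigenvalue different from $1$.
\end{Prop}

\begin{proof}
We evaluate vanishing functionals on the vectors
$(c_1,\ldots,c_n)\in\bigoplus\rho_{y_j}$ given by Lemma~\ref{rho}. For (i) let
$\Delta$ be the dual hypersurface. The vanishing functionals are
$\ell_x(c_1)-\ell_x(c_2)$. They are proportional, so $r=1$.
\par
Next let $\Delta$ consist of the hyperplanes through the image of a point
$b\in Y$, and say that $y_1$ tends to $b$. The zeros on the sheets $x$ and
$\gamma_bx$ collide. So the functionals $\ell_x((\gamma_b-1)c_1)$ are
proportional, which proves (ii).
\par
If a base point $z$ lies over $b$ and $x$ is adjacent to $z$, then $\ell_x(c_1)$
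is a vanishing functional too. A collision involving a zero over $y_j$ with
$j\neq1$ would give a functional whose restriction to $\rho_{y_j}$ is
$\pm\ell_{x'}$ or $\ell_{x'}-\ell_{x''}$. This is non-zero, so there is no such
collision. If $b$ were not a branch point, all multiple zeros of $\omega_0$ would
thus be double zeros at base points. By Lemma~\ref{collide} all of $V$ would be
tangent to $\Delta$, which is absurd. So $\gamma_b\neq1$, and $\ell_x$ spans the
image of $\gamma_b-1$ on $\rho^\vee$.
\end{proof}

We call $B$ {\em cyclic} if there are exactly $r$ distinct lines $\CC\ell_x$. This
is the case if $r=1$.

\begin{Lemma}\label{base}
If $V$ has a base point, then $B$ is cyclic.
\end{Lemma}

\begin{proof}
Fix a $G$-invariant Hermitian product on $\rho^\vee$. Let $z$ be a base point over
$b$, and let $\ell$ be the functional of an adjacent sheet. For any sheet $x$ write
$\ell_x=a\ell+\ell'$ with $\ell'$ orthogonal to $\ell$, that is, fixed by
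$\gamma_b$. Suppose $a\neq0$. Then $x$ is adjacent to a ramification point $z'$ of
the same index as $z$. On this sheet a form $\eta\in V$ equals $a$ times its germ
at $z$ plus the pullback of a holomorphic form near $b$. Both terms vanish at
$z'$. So $z'$ is a base point, and $\ell'=0$ by Proposition~\ref{refl}(iii). Thus
every $\ell_x$ is proportional or orthogonal to $\ell$. Since $G$ is transitive on
the sheets, the distinct lines $\CC\ell_x$ are pairwise orthogonal.
\end{proof}

\subsection{The cyclic case}
This case gives the first two entries of the list.

\begin{Prop}\label{cyclic}
If $B$ is cyclic, it is a component of a stratum of $k$-differentials with
$k\geq3$ or a sextic manifold.
\end{Prop}

\begin{proof}
The scalars that preserve the orbit $\{\ell_x\}$ form a cyclic group, say of order
$k$. It commutes with $G$, so it acts on $X$ over $Y$. The system $\rho$ lies in
the eigenspace of $\phi_*\CC$ for a faithful character $\chi$, and equals it
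because both have rank $r$. Lemma~\ref{rho} gives $k\geq3$. By
Proposition~\ref{refl}(iii) every base point has a non-trivial stabilizer, so
$\chi$-eigenfunctions on $Z$ vanish there. By Lemma~\ref{rho} again, $R$ is the
full $\chi$-eigenspace of $\CC^Z/\CC$, and $\LL^{0,1}=H^{0,1}(X)_\chi$. Let
$B'\supset B$ be the component of the stratum of $k$-differentials containing $B$.
If $\LL=H^1(X)_\chi$, then $B=B'$.
\par
Otherwise the orthogonal complement of $\LL$ in $H^1(X)_\chi$ is a non-zero flat
subbundle of $H^{1,0}$. Let $\eta\neq0$ lie in it, and let
$\beta\in H^{1,0}(X)_{\ol\chi}$. Apply \eqref{ks} to a vector $c\in\rho_{y_1}$
supported on one orbit of the cyclic group. The left side is zero, and the $k$
terms on the right are equal. So $\eta\beta$ vanishes at a general point, and
$\beta=0$. Hence $H^1(X)_\chi$ is definite.
\par
Let the cyclic quotient of $X$ have genus $g'$ and $n'$ branch points, with local
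exponents $\alpha_i\in(0,1)$. The Chevalley--Weil formula gives
$$g'-1+\textstyle\sum\alpha_i=\dim H^{0,1}(X)_\chi=0,\qquad
2g'-2+n'=\dim H^1(X)_\chi\geq3 .$$
So $g'=0$, $n'\geq5$ and $\sum\alpha_i=1$. By Lemma~\ref{move}(iii) the images of
$B$ and $B'$ in $M_g$ both have dimension $\dim R$. Thus the branch points move
freely along $B$, and $\LL$ is invariant under a subgroup of finite index in the
Lauricella monodromy group $\Gamma$ of $H^1(X)_\chi$.
\par
The group $\Gamma$ is irreducible and generated by complex reflections
(\cite{DM86}). The identity component of its Zariski closure is semisimple
(\cite{De71}, 4.2.9) and preserves $\LL$. If this component were non-trivial, it
would have an irreducible submodule $S$ of dimension at least two. For a
reflection $\gamma\in\Gamma$ we would have $\gamma S\cap S\neq0$, hence
$\gamma S=S$. Then $S$ would be the whole space, contrary to the invariance of
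$\LL$. So $\Gamma$ is finite. For $n'\geq5$ and $\sum\alpha_i=1$ this happens only
for
$$(\alpha_i)=\tfrac16(1,1,1,1,2)\quad\text{and}\quad(\alpha_i)=\tfrac16(1,1,1,1,1,1),$$
by \cite{CW92} (see also \cite{GV}, Corollary~3). These are the curves $y^6=f(x)$
of Section~\ref{secex}, and $B$ is a sextic manifold.
\end{proof}

\subsection{The non-cyclic case}
Now suppose that $B$ is not cyclic. By Proposition~\ref{refl} and
Lemma~\ref{base} we have $p=2$ and $Y=\PP^1$, and $V$ has no base points. The group
$G$ is generated by reflections $\gamma_i$, one for each branch point, with
product one. Let $e_i$ be the order of $\gamma_i$ and put $\mu_i=1-1/e_i$. A
general form in $V$ does not vanish at the ramification points. So the
non-trivial local exponent of $\rho$ is that of $u^{-\mu_i}du$. Fix a functional
$\ell=\ell_x$. We consider mirrors in $\rho^\vee$. Since $\rho\neq\ol\rho$, we
have:
\par\medskip\noindent
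(N) {\em No $G$-invariant real structure on $\rho^\vee$ makes a non-zero multiple
of $\ell$ real.}

\begin{Prop}\label{group}
The group $G$ is the Shephard--Todd group $G_4$, the functional $\ell$ lies on a
mirror, and there are six branch points.
\end{Prop}

\begin{proof}
For a conjugacy class $C$ of mirrors, let $m_C$ be the sum of the $\mu_i$ for
which the mirror of $\gamma_i$ lies in $C$. The product of the equations of the
mirrors in $C$ defines a non-trivial character of $G$. Up to inversion, it is the
determinant on the reflections with mirror in $C$, and it is trivial on the other
reflections. Since the $\gamma_i$ generate $G$ and have product one, $m_C$ is a
positive integer.
\par
Let $\nu_C$ be the proportion of the mirrors in $C$ that do not contain $\ell$. It
is also the proportion of the sheets moved by a reflection with mirror in $C$. As
$\deg\phi=2g-2$, the Riemann--Hurwitz formula reads
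\begin{equation}\label{rh}
\textstyle\sum_C m_C\,\nu_C=3 .
\end{equation}
Each reflection acts non-trivially on exactly one irreducible summand of $\rho$.
The orbit of the restriction of $\ell$ to a summand defines a quotient curve of
$X$. The components of the forms in $V$ descend to it, and their ratio is its map
to $\PP^1$. The degree of this map is thus at most the degree of the canonical
bundle. By Riemann--Hurwitz the summand contributes at least $3$ to \eqref{rh}.
So $\rho$ is irreducible. By the Chevalley--Weil formula
$\dim H^{1,0}(\rho)=\sum\mu_i-r$, and hence
\begin{equation}\label{cw}
\textstyle\sum_C m_C\geq r+2 .
\end{equation}
We compare \eqref{rh} and \eqref{cw} with the classification of irreducible
complex reflection groups (\cite{ST54}).
\par\smallskip
{\it Case $r=2$.} Some $\nu_C$ is less than one, so $\ell$ lies on a mirror. Let
its class $C$ have $o$ elements, and let $m'$ be the sum of the numbers $m_{C'}$
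for $C'\neq C$. Then \eqref{rh} says $m_C(1-1/o)+m'=3$. So $o$ divides $m_C$, and
$o\leq4$. Since $B$ is not cyclic, $o\geq3$. If $o=3$, the projective image of $G$
is $S_3$ and the reflections with mirror in $C$ have order two. Moreover $m'=1$, so
the remaining $\gamma_i$ have order two as well. Then $G$ is a real dihedral
group, contrary to (N). If $o=4$, then $m_C=4$ and $m'=0$. The only group of rank
two with exactly four mirrors, all conjugate, is $G_4$. Its reflections have order
three, so there are six branch points.
\par
In all other cases we show that the left side of \eqref{rh} exceeds $3$.
\par\smallskip
{\it Case $G=S_{r+1}$, $r\geq3$.} By (N) the coordinates of $\ell$ take at least
three values. So $\ell$ lies off at least $2r-1$ mirrors, and
$\nu\geq 2(2r-1)/(r(r+1))>3/(r+2)$.
\par\smallskip
{\it Case $G=G(m,e,r)$, $m\geq2$, $r\geq3$.} There is one class $C_1$ of mirrors
$x_i=\zeta x_j$, and possibly one class $C_2$ of coordinate hyperplanes. We write
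$m_1,m_2,\nu_1,\nu_2$ for the associated numbers. It takes at least $2r-2$
transpositions with product one to generate $S_r$, so $m_1\geq r-1$. Let $\ell$
have $a$ non-zero coordinates. Then $\nu_2=a/r$, and $a\geq2$ because $B$ is not
cyclic.
\par
Suppose $a<r$. The vector $\ell$ lies on none of the $m$ mirrors attached to a zero
and a non-zero coordinate, and on at most one of those attached to two non-zero
coordinates. By concavity in $a$,
$$\nu_1\geq\frac{a(4r-3a-1)}{2r(r-1)}\geq
\min\Big\{\frac{4r-7}{r(r-1)},\ \frac{r+2}{2r}\Big\}\geq\frac2r .$$
With \eqref{cw} this gives
$$m_1\nu_1+m_2\nu_2\geq(r-1)\nu_1+\frac6r\geq
\min\Big\{4-\frac1r,\ \frac{r^2+r+10}{2r}\Big\}>3 .$$
Suppose $a=r$, so that $\nu_2=1$. If $m\geq3$, then $\nu_1\geq2/3$. If $m=2$, then
by (N) the coordinates of $\ell$ are not all equal up to sign, and so
$\nu_1\geq1/2+1/r$. In both cases $\nu_1>3/(r+2)$.
\par\smallskip
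{\it Case $G$ exceptional, $r\geq3$.} The lists of parabolic subgroups
(\cite{OT92}, Appendix~C) give the following maximal values of $1-\nu_C$.
$$\renewcommand{\arraystretch}{1.4}
\begin{array}{c|cccccccc}
G&G_{23}&G_{24}&G_{25}&G_{26}&G_{27}&G_{28}&G_{29}&G_{30}\\ \hline
r&3&3&3&3&3&4&4&4\\
1-\nu_C&\frac5{15}&\frac4{21}&\frac4{12}&\frac4{12},\frac39&\frac5{45}&
\frac6{12},\frac6{12}&\frac{12}{40}&\frac{15}{60}\\[2ex]
G&G_{31}&G_{32}&G_{33}&G_{34}&G_{35}&G_{36}&G_{37}\\ \hline
r&4&4&5&6&6&7&8\\
1-\nu_C&\frac{15}{60}&\frac{12}{40}&\frac{18}{45}&\frac{45}{126}&\frac{20}{36}&
\frac{36}{63}&\frac{63}{120}
\end{array}$$
Hence $\nu_C>3/(r+2)$, except that equality is possible for $G_{28}=W(F_4)$. There
a non-zero vector lies on at most nine mirrors, so the inequality is strict for
one of the two classes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{class}]
The tetrahedral manifold has $r=2$ and falls under the non-cyclic case. Otherwise
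its quotient curve $X_0$ would have degree $2k\geq6$ over $\PP^1$. Then $X_0=X$, and
the map $x$ would have a deck transformation of order $k\geq3$, which it does not.
By Proposition~\ref{cyclic} it now suffices to show that there is only one
non-cyclic $B$.
\par
Use Proposition~\ref{group} to identify $(\rho,G,\ell)$ with one fixed model for
$G_4$. Its basic invariants $I_4$ and $I_6$ can be normalized so that
$I_4^3-I_6^2=J^3$, where $J$ is the product of the equations of the four mirrors in
$\rho$. Given a general $\omega\in B$, choose a coordinate $x$ on $Y$ such that the
zeros of $\omega$ lie over $\infty$. Then $\omega=\ell(w)\,dx$ for a multivalued
function $w$ with values in $\rho$. It is $O(x^{-3})$ at infinity, and it has exact
order $-2/3$ at each of the six branch points. Therefore
$$I_4(w)=1/f^2,\qquad I_6(w)=f_1/f^4,\qquad J(w)^3=(f^2-f_1^2)/f^8,$$
where $f$ is a suitably scaled sextic vanishing at the branch points and
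$\deg f_1\leq6$. Here $I_4(w)\neq0$ because $\rho$ is irreducible. The leading
coefficient of $w$ at a branch point is a zero of $I_4$, hence not a zero of $I_6$.
So $f$ and $f_1$ are coprime. As $J(w)$ is holomorphic away from the branch points,
the coprime polynomials $f+f_1$ and $f-f_1$ are the cubes of polynomials $A_1$ and
$A_2$ of degree at most two.
\par
The pair $(A_1,A_2)\in\CC^6$ determines $w$ up to $G$, and hence $(X,\omega)$. We
have $\dim B\geq p+r=4$, and the choice of $x$ adds two parameters. So the pairs
that come from $B$ form a dense constructible subset of $\CC^6$. Any two non-cyclic
manifolds thus have a dense subset in common, and they are equal.
\end{proof}

\section{The generic stratum: Ball quotients}\label{secball}

If $p=1$ and $R=0$, the periods give $B/\CC^*$ a complex hyperbolic structure of
dimension $q$. Cyclic covers of $\PP^1$ show that $q$ can be arbitrarily large if
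zeros of higher order are allowed. For simple zeros there is a sharp bound.

\begin{Thm}\label{ball}
Let $B$ be a linear manifold in the generic stratum with $R=0$. Then
$\dim B\leq4$. If $\dim B=4$, then $B$ covers the Deligne--Mostow family
$(y^3=f(x),\,dx/y)$ with $\deg f=6$.
\end{Thm}

\begin{proof}
Lemma~\ref{move} gives $p=1$. Suppose that $q\geq3$. By Theorem~\ref{main}, $\LL$
is irreducible, and $\LL\cap\ol\LL=0$ since $p\neq q$. Choose a flat local basis
$e_0,\ldots,e_q$ of $\LL$ and normalize $\omega=e_0+\sum t_je_j$. Then $t\in\CC^q$
is a local coordinate on $B/\CC^*$. Let $e_j^*$ be the basis of $\ol\LL$ that is
dual for the intersection pairing, lifted to $\ol\TT\cong\ol\LL$. The holomorphic
forms in $\ol\LL$ are the classes that pair to zero with $\omega$. They have the
basis $\eta_j=e_j^*-t_je_0^*$. By Lemma~\ref{mixed}(ii) this formula also gives
their relative periods.
\par\smallskip
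{\it The adjoint form.} Put $\eta=(\eta_1,\ldots,\eta_q)$, and let $U=\int\eta$ be
its primitive based at one zero of $\omega$. In local coordinates $(x,t)$ on the
family of curves let $\partial_vU$ be the derivative in the direction $v\in\CC^q$
with $x$ fixed. A change of the coordinate $x$ changes $\partial_vU$ by a multiple
of $\eta/dx$. Continuation along a cycle $\delta$ changes it by
$-e_0^*(\delta)v$. So $v\wedge\partial_vU\wedge\eta$ is a well-defined holomorphic
one-form on $X$ with values in $\Lambda^3\CC^q$. If $x$ is constant along a zero of
$\omega$, then at that zero $\partial_vU$ is the derivative of a relative period,
hence a multiple of $v$. So the one-form vanishes at all zeros of $\omega$. These
are simple, and therefore
\begin{equation}\label{adjoint}
v\wedge\partial_vU\wedge\eta=Q(v)\,\omega
\end{equation}
for a quadratic map $Q:\CC^q\to\Lambda^3\CC^q$ that depends only on $t$.
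\par
We claim that $Q\neq0$. Otherwise, at each point $x$ the linear maps
$v\mapsto\partial_vU$ and $v\mapsto v$ from $\CC^q$ to $\CC^q/\CC\eta(x)$ have
proportional values. The second has rank at least two, so the first is a multiple
$\lambda(x)$ of the second. The line $\CC\eta(x)$ extends over the common zeros of
the $\eta_j$. So $\lambda$ is a multivalued holomorphic function on all of $X$, and
$-d\lambda$ is a holomorphic form of class $e_0^*$. This is impossible, as $e_0^*$
pairs non-trivially with $\omega$.
\par
By \eqref{adjoint} we have $Q(v)\wedge\eta(x)=0$ for all $x$, and the vectors
$\eta(x)$ span $\CC^q$. For $q\geq4$ this forces $Q=0$. Hence $q=3$, which proves
the bound.
\par\smallskip
{\it The case of equality.} Now $Q$ is a non-zero quadratic form, and
$Q(\eta(x))=0$. So $\eta$ maps $X$ onto a smooth conic. We write $\eta=n\theta$,
where $\theta$ is a one-form and $n=n(x,t)$ is a vector of quadratic polynomials in
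a function $x:X\to\PP^1$ that parameterizes the conic. We use this $x$ as
coordinate and denote derivatives in $x$ by primes. With $\theta=\vartheta\,dx$ and
$y=\omega/\theta$, equation \eqref{adjoint} becomes
\begin{equation}\label{det}
\det(v,\partial_vU,n)=y\,Q(v).
\end{equation}
Differentiating in $x$ and using $U'=\vartheta n$ gives
$$\vartheta\det(v,\partial_vn,n)+\det(v,\partial_vU,n')=y'Q(v).$$
Now substitute $v=n'+an$ with $a\in\CC$. These vectors lie on the tangent line of
the conic, so $Q(v)=Q(n')\neq0$. By \eqref{det} the second determinant equals
$-a\,y\,Q(n')$. Comparing coefficients of $a$ we obtain
$$\vartheta\det(n',\partial_{n'}n,n)=y'\,Q(n'),\qquad
\vartheta\det(n',\partial_nn,n)=y\,Q(n').$$
The determinants and $Q(n')$ are polynomials in $x$. Thus $y'/y$ and $\vartheta/y$
are rational functions of $x$.
\par
It follows that all branches of $y$ are constant multiples of each other. So the
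curve $X_0$ with function field $\CC(x,y)$ is a cyclic cover of $\PP^1$. Let $\chi$
be the character of $y$. The forms $\eta_j$ descend to $X_0$ with character $\chi$,
and $\omega=y\theta$ descends with character $\chi^2$. This holds for all nearby
$t$, so $\LL$ has character $\chi^2$ and $\ol\LL$ has character $\chi^{-2}$. Since
$\eta_j\in\ol\LL$, we get $\chi^3=1$, that is, $y^3=f(x)$ with $f$ rational.
\par
The left side of \eqref{det} does not depend on the coordinate used to define
$\partial_vU$. So $y$ is regular wherever $x$ is finite, and it is $O(x^2)$ over
infinity. Hence $f$ is a polynomial of degree at most six. The genus of $X_0$ is at
least four, since $\omega,\eta_1,\eta_2,\eta_3$ are independent. So $f$ has six
distinct zeros as a binary sextic. The holomorphic forms with character $\chi^2$
are then the multiples of $dx/y$. Thus $(X,\omega)$ is pulled back from a member of
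the Deligne--Mostow family. That member is general, because the absolute periods
have rank four.
\end{proof}

\begin{Q}
Let $B$ be a linear manifold in the generic stratum with $p=1$, $q\geq3$ and
$R\neq0$. Does $B$ still cover the Deligne--Mostow family?
\end{Q}

A positive answer, together with Theorems~\ref{class} and \ref{ball}, would
classify up to covers all non-real linear manifolds with $d\geq4$ in the generic
stratum.

\end{document}
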